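\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill$\Box$\bigskip}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\Prob}{\mathrm{Prob}}

\title{Magnetic Lorentz gas at fixed density:\\
kinetic limit and diffusion down to the percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A charged particle moves in the plane among Poisson distributed hard disks of
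radius $\e$, in a transverse magnetic field so strong that the Larmor radius is comparable
with the distance between the disks. The density is kept fixed as $\e\to0$. The particle
then collides about $1/\e$ times with a disk before hopping to another one, and it keeps
returning to disks already visited. We prove that, for a typical configuration, the motion
follows an explicit hopping process with memory, built from random lattices, for a number
of hops growing as a power of $1/\e$. We deduce convergence to a nondegenerate Brownian
motion at every density above the threshold of continuum percolation, which is the threshold
predicted in the physics literature. The diffusion coefficient is comparable, uniformly in
the density, to that of a resistor network.

\bigskip
\begin{center}{\bf R\'esum\'e}\end{center}

\noindent Une particule charg\'ee se d\'eplace dans le plan parmi des disques durs de rayon
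$\e$, r\'epartis selon un processus de Poisson, dans un champ magn\'etique si intense que le
rayon de Larmor est comparable \`a la distance entre les disques. La densit\'e reste fixe
lorsque $\e\to0$. Nous montrons que, pour une configuration typique, le mouvement suit un
processus de sauts avec m\'emoire, construit \`a partir de r\'eseaux al\'eatoires, pendant un
nombre de sauts qui cro\^{\i}t comme une puissance de $1/\e$. Nous en d\'eduisons la
convergence vers un mouvement brownien non d\'eg\'en\'er\'e pour toute densit\'e sup\'erieure
au seuil de percolation. Le coefficient de diffusion est comparable, uniform\'ement en la
densit\'e, \`a celui d'un r\'eseau de r\'esistances.
\end{abstract}

\noindent{\it Keywords:} Lorentz gas; strong magnetic field; self-recollisions; random
lattices; continuum percolation; invariance principle.

\section{Introduction}

Let $\omega$ be a Poisson point process of intensity $\rho>0$ in $\R^2\simeq\mathbb C$, with
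one more point added at the origin, and let $\PP,\EE$ be its law and expectation. Each
$c\in\omega$ is the center of a fixed hard disk (obstacle) of radius $\e$. A charged point
particle of unit speed moves in a constant magnetic field orthogonal to the plane and is
specularly reflected by the obstacles. We take the Larmor radius as unit of length, so that
a free orbit is a unit circle, run counterclockwise in time $2\pi$. The orbit with center
$q$ crosses the obstacle $c$ when
$$|q-c|=1+\e b\;,\qquad -1<b<1\;,$$
and $b$ is called the impact parameter. At time zero the particle hits the obstacle at the
origin, coming along the orbit with center $1+\e b_0^\e$, where $b^\e_0$ is uniform in
$(-1,1)$. Once $\omega$ is given there is no other randomness. We write $\mathbf P_\omega$
for the corresponding probability and $X^\e(t)$ for the position of the particle.

Without field, the low-density limit $\rho\sim1/\e$ of this model is governed by the linear
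Boltzmann equation \cite{Ga,Sp,BBS}. Bobylev, Maa\o, Hansen and Hauge \cite{BMHH,BMHH1}
found that the field produces memory in that limit: after a collision the particle may
complete a turn and hit the same obstacle again (self-recollision). Their kinetic equation
was derived rigorously by Nota, Saffirio and Simonella \cite{NSS}. Diffusive limits were
then obtained by Lutsko and T\'oth \cite{LT}, up to times $o(1/(\e|\log\e|))$, and by Nota,
Nowak and Saffirio \cite{NNS}. In all these theorems $\rho$ is at least of order $1/\e$, so
that the number of obstacles within a Larmor radius diverges.

Here we keep $\rho$ fixed. This is the regime of strong fields, where the model is expected
to undergo a transition from conductor to insulator. Call two centers {\it neighbours} if
their distance is less than $2$. Up to corrections of order $\e$, the particle can pass only
from an obstacle to a neighbour. The resulting graph has a critical intensity
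$\rho_c\in(0,\infty)$: it has a unique infinite cluster if $\rho>\rho_c$, and none if
$\rho\le\rho_c$ \cite{MR,ATT}. Clearly there is no transport below the threshold. The
prediction that transport sets in exactly at the threshold goes back to Baskin, Magarill and
Entin \cite{BME}; see also \cite{BMHH1} and the simulations in \cite{KS,SFHF}. We know of no
published kinetic or diffusive limit theorem in this regime. The purpose of this paper is to
prove both, and thereby to establish the prediction in the limit of small obstacles.

A short computation gives the time scale. The centers of the orbits crossing the obstacle $c$
fill an annulus $\mathcal A_c$ of area $4\pi\e$. If $c'$ is a neighbour at distance $r$, then
$\mathcal A_c\cap\mathcal A_{c'}$ has two small components, one on each side of the line from
$c$ to $c'$. To leading order each of them occupies a fraction $\e\,a(r)$ of $\mathcal A_c$,
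where
\begin{equation}\label{eq:a}
a(r):=\frac{2}{\pi r\sqrt{4-r^2}}\ \ge\ \frac1\pi\;.
\end{equation}
We therefore measure time in units of $2\pi/\e$. If the successive orbit centers were
independent and uniform in $\mathcal A_c$, the limit would be the random walk which jumps
between neighbours at rate $2a(r)$. For $\rho>\rho_c$, let $\PP^\infty$ be $\PP$ conditioned
on the origin being in the infinite cluster. The diffusion coefficient of that walk is given
by the variational formula for the resistor network (see \cite{DFGW})
\begin{equation}\label{eq:Dstar}
D_*(\rho):=\inf_{\varphi\ \mathrm{bounded}}\ \EE^\infty\sum_{c\in\omega,\ 0<|c|<2}
a(|c|)\left(c^{(1)}+\varphi(\omega-c)-\varphi(\omega)\right)^2 ,
\end{equation}
where $c^{(1)}$ is the first coordinate of $c$.

The orbit centers are however far from independent. They follow a rigid rotation around $c$,
and the true limit is a different process, which we now describe.

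We call {\it gates} of $c$ the components of the sets $\mathcal A_c\cap\mathcal A_{c'}$, and
label them by $p=(c,c',\pm)$, with $+$ for the left side of the line from $c$ to $c'$. Seen
from $c'$, the same gate is $\bar p=(c',c,\mp)$. We set
$$a_p:=a(|c-c'|)\;,\qquad \sigma_p:=\pm\,a_p/2\;.$$
Suppose that the particle arrives at $c$ through the gate $p$, and that $w$ was its impact
parameter on the {\it previous} obstacle. Let $L$ be a random lattice of covolume one in
$\R^2$, distributed according to the $SL_2(\R)$-invariant probability. To the gates $j$ of
$c$ we attach the translates
\begin{equation}\label{eq:lat}
\Lambda_p=L+(0,\sigma_pw)\;,\qquad\Lambda_j=L+z_j\quad(j\ne p)\;,
\end{equation}
where, given $L$, the $z_j$ are independent and uniform in $\R^2/L$. The {\it exit}
$(p',w',\tau)$ is defined by requiring that $\tau$ be the smallest positive number such that
\begin{equation}\label{eq:exit}
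(\tau,\sigma_{p'}w')\in\Lambda_{p'}\qquad\mbox{for some gate $p'$ of $c$ and some }|w'|<1\;.
\end{equation}
The particle leaves through $p'$ after a time $\tau$, and hits the next obstacle with impact
parameter $w'$. For the first step we use a fictitious entrance $p=\circ$, which is not a
gate, so that all the translates in \eqref{eq:lat} are uniform. Iterating with independent
lattices, we obtain the {\it hopping process} $(c_n,b_n,t_n)_{n\ge0}$ of obstacles, impact
parameters and arrival times (Definition \ref{def:hop}). Notice that $b_{n+1}$ depends on
$b_{n-1}$. Moreover, the waiting times are not exponential: $\Prob(t_1>t)$ is of order $1/t$
(Proposition \ref{prop:exit}).

We denote by $(c_n^\e,b_n^\e,t_n^\e)$ the corresponding variables of the mechanical particle
(Definition \ref{def:hops}). The first result compares the two sequences in a fixed
configuration.

\begin{theorem}\label{thm:kin}
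There is an absolute constant $\gamma>0$ with the following property. For every $\rho>0$
there is $C_\rho$ such that, for $\e$ small and for all $\omega$ outside a set of probability
at most $C_\rho\,\e^\gamma$, the mechanical process and the hopping process can be coupled so
that, with probability at least $1-\e^\gamma$,
\begin{equation}\label{eq:kin}
c^\e_n=c_n\;,\qquad|b_n^\e-b_n|\le\e^\gamma\;,\qquad|t_n^\e-t_n|\le\e^\gamma
\qquad\mbox{for all }n\le\e^{-\gamma}\;.
\end{equation}
(If the origin has no neighbour, this means that neither process hops.)
\end{theorem}

If the cluster of the origin is finite, its distance from the other centers is almost surely
larger than $2$, and for small $\e$ the trajectory is bounded for all times. The second
result shows that this is the only obstruction to diffusion.

\begin{theorem}\label{thm:diff}
For every $\rho>\rho_c$ there is $D(\rho)\in(0,\infty)$ such that, whenever $T_\e\to\infty$
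and $\e^\gamma T_\e\to0$, the law under $\mathbf P_\omega$ of
\begin{equation}\label{eq:W}
W^\e(t):=T_\e^{-1/2}\,X^\e\!\left(2\pi\e^{-1}T_\e\,t\right),\qquad t\in[0,1]\;,
\end{equation}
converges weakly on $C([0,1],\R^2)$, in $\PP^\infty$-probability, to the law of
$\sqrt{2D(\rho)}\,W$, where $W$ is a standard planar Brownian motion. Furthermore, with an
absolute constant $C$,
\begin{equation}\label{eq:comp}
C^{-1}D_*(\rho)\le D(\rho)\le C\,D_*(\rho)\qquad\mbox{for all }\rho>\rho_c\;.
\end{equation}
\end{theorem}

Some comments on the scope of these results:\\
(i) Time and $1/\e$ diverge together, as in \cite{LT}. The exponent $\gamma$ is small and we
make no attempt to optimize it. We do not prove diffusion at fixed $\e$ as $t\to\infty$.\\
(ii) By \eqref{eq:comp}, $D$ and $D_*$ have the same critical behaviour as
$\rho\downarrow\rho_c$. Simulations with obstacles of finite size give exponents different
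from those of ordinary percolation, an effect tentatively ascribed in \cite{SFHF} to weak
links between barely connected obstacles. By \eqref{eq:a}, no weak link survives in our
limit.\\
(iii) A particle started at a typical point of phase space circles forever with probability
tending to one. This is why we start from a collision.

The organizing idea of the proof is taken from \cite{NSS}. A chain of self-recollisions is
treated as one deterministic event, and a Markov structure is sought only in the passages
between different obstacles. As in \cite{Ga,NSS}, it is then enough to bound from below the
weight of the nonpathological paths, because the normalization takes care of the rest. In
\cite{NSS} every passage leads to a new Poisson point, which supplies the randomness. At
fixed density the same obstacles are met again and again, and the randomness must come from
the dynamics. It is produced by the self-recollisions themselves: a chain of $k$ of them
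stretches an interval of impact parameters by a factor of order $k/\e$. We follow these
intervals by an elementary version of the standard pairs of \cite{CD}.

Finally, we recall where the other ingredients come from. Random lattices describe the
Boltzmann-Grad limit of the periodic Lorentz gas \cite{MS} (see \cite{CG} for an approach by
continued fractions), and several translates of one lattice describe the hitting of several
small targets by an integrable flow \cite{DMS}. We need a version with a power rate and a
growing number of targets, which we deduce from the equidistribution of horocycles by a
second moment argument. The invariance principle uses the martingale method of \cite{KV}, as
extended to persistent walks in \cite{To} and to the sector condition in \cite{Va}; see
\cite{KLO}. It works down to $\rho_c$ because the exit law satisfies a Doeblin bound whose
constant does not depend on the local geometry.

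Section \ref{sec:mech} describes the mechanical process and Section \ref{sec:hop} the hopping
process. Theorems \ref{thm:kin} and \ref{thm:diff} are proved in Sections \ref{sec:kin} and
\ref{sec:diff}. The letter $C$ denotes absolute constants, and $C_\rho$ constants depending
on $\rho$.

\section{The Lorentz process}\label{sec:mech}

We stop the particle if its motion ceases to be defined (start inside an obstacle,
simultaneous contacts, accumulation of collisions). This does not happen on the events used
below.

\begin{definition}[Self-recollision and hop]\label{def:hops}
A collision at a positive time is a self-recollision if the previous collision was with the
same obstacle, and a hop otherwise. We denote by $c_n^\e$, $b_n^\e$ and $2\pi\e^{-1}t_n^\e$
the obstacle, the impact parameter and the time of the $n$-th hop, with $c_0^\e=0$,
$t^\e_0=0$.
\end{definition}

A collision is determined by the obstacle $c$ and by the center $q\in\mathcal A_c$ of the
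incoming orbit. On $\mathcal A_c$ we use the coordinates
$$q=c+(1+\e b)\,e^{2\pi ix}\;,\qquad x\in\T:=\R/\Z\;,\quad|b|<1\;.$$
The next lemma is the self-recollision map of \cite{BMHH1,NSS}, written for the orbit centers.

\begin{lemma}\label{lem:twist}
A collision with $c$ changes $(x,b)$ into $(x+\alpha(b),b)$, where $\alpha(b)\in(0,1)$ is
given by
\begin{equation}\label{eq:alpha}
\cos\left(\pi\alpha(b)\right)=b+\frac{\e(1-b^2)}{2(1+\e b)}\;.
\end{equation}
\end{lemma}

\pf The triangle formed by $c$, $q$ and the collision point has sides $1+\e b$, $1$ and $\e$.
By the law of cosines its angle at $c$ is $\pi\alpha(b)$. Since the motion is
counterclockwise, the collision point is $c+\e e^{2\pi ix+i\pi\alpha(b)}$. The outgoing
circle is the mirror image of the incoming one in the line through $c$ and this point. \qed

For $\e$ small and $|b|\le1-\eta$, differentiation of \eqref{eq:alpha} gives
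\begin{equation}\label{eq:dalpha}
1/4\le|\alpha'(b)|\le C\eta^{-1/2}\;,\qquad|\alpha''(b)|\le C\eta^{-3/2}\;.
\end{equation}

Suppose that the obstacle $c$ overlaps no other one. After a collision with $c$, a
self-recollision follows if the new orbit center lies in no other closed annulus. If it lies
in $\mathcal A_{c'}$ and in no further closed annulus, then a hop to $c'$ follows, because
the part of the orbit outside the obstacle $c$ is a single arc. This arc has length
$2\pi-O(\e)$. Hence, if the $n$-th visit consists of $k$ collisions,
\begin{equation}\label{eq:time}
t_{n+1}^\e-t_n^\e=\e k+O(\e+\e^2k)\;.
\end{equation}

It remains to locate the gates. For $p=(c,c',\pm)$ with $c'-c=re^{i\vartheta}$, put
\begin{equation}\label{eq:delta}
\delta_p:=\frac{\vartheta\pm\arccos(r/2)}{2\pi}\;,\qquad
\lambda_p:=-\left(1-\frac{r^2}2\right)\sigma_p\;.
\end{equation}

\begin{lemma}\label{lem:gate}
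Let $h$ be small, $\e\le h^3$ and $h\le r\le2-h$. The point $(x,b)$ of $\mathcal A_c$ is at
distance $1+\e w$ from $c'$, with $|w|\le1$, if and only if
$$x=\delta_p+\e\,G_p(w,b)\pmod 1$$
for one of the two gates $p=(c,c',\pm)$. Here $G_p$ is smooth, and
$G_p(w,b)-\sigma_pw-\lambda_pb$ is bounded by $C\e h^{-C}$ together with its first
derivatives.
\end{lemma}

\pf By the law of cosines the condition reads
$$\cos(2\pi x-\vartheta)=\frac{(1+\e b)^2+r^2-(1+\e w)^2}{2r(1+\e b)}
=\frac r2-\frac\e r\left(w-\Big(1-\frac{r^2}2\Big)b\right)+O(\e^2/h)\;,$$
and the derivatives of the remainder obey the same bound. The right hand side stays in
$[-1/2,1-h/4]$, where the first two derivatives of $\arccos$ are $O(h^{-3/2})$. Expanding
around $r/2$ and using \eqref{eq:a} gives the result. \qed

For the fictitious entrance we set $\delta_\circ=\sigma_\circ=\lambda_\circ=0$ and
$G_\circ=0$.

\section{The hopping process}\label{sec:hop}

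We shall use Siegel's formula \cite{Si}: the mean number of nonzero points of $L$ in a Borel
set $A$ is $|A|$, and the mean number of primitive points is $6|A|/\pi^2$. Also, for fixed
$L$ and $z$ uniform in $\R^2/L$,
\begin{equation}\label{eq:camp}
E\sum_{y\in L+z}f(y,L+z)=\int_{\R^2}f(y,L+y)\,dy\;,\qquad f\ge0\;.
\end{equation}
Together these formulas show that, for random $L$ and $z$, the number of points of $L+z$ in
$A$ has mean and variance equal to $|A|$.

Fix a center $c$ with at least one neighbour, hence at least two gates. Let
$$a_c:=\sum_{p}a_p\;,\qquad\nu_c(p,dw):=\frac{a_p}{a_c}\,\frac{dw}2\;,$$
where $p$ runs over the gates of $c$ and $w$ over $(-1,1)$. We call
$(0,\infty)\times(-|\sigma_j|,|\sigma_j|)$ the {\it strip} of the gate $j$, and denote by
$K_c(p,w;\cdot)$ the law of $(p',w')$ in \eqref{eq:exit}.

\begin{proposition}\label{prop:exit}
The exit is almost surely well defined and $K_c(p,w;\cdot)\ll\nu_c$. Moreover:
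\begin{enumerate}
\item[(i)] $\Prob(\tau>t)\le\pi/t$. If $p=\circ$, then also
$\liminf_{t\to\infty}t\,\Prob(\tau>t)>0$.
\item[(ii)] The measure $\nu_c$ is invariant for $K_c$. If $(p,w)$ has law $\nu_c$, the mean
of $\tau$ is $1/a_c$.
\item[(iii)] For every gate $p$ and every $w$, $\ K_c(p,w;\cdot)\ge\kappa_0\,\nu_c$ with
$\kappa_0:=3/\pi^2$.
\item[(iv)] Construct the exits for $(p,w)$ and $(p,\hat w)$ with the same $L$ and $z_j$, and
let $t>0$. Outside an event of probability $\pi/t+2|\sigma_p|\,t\,|w-\hat w|$, they have the
same gate and the same time, and $|w'-\hat w'|\le|w-\hat w|$.
\end{enumerate}
\end{proposition}

\pf There is always a gate $j\ne p$, and the part of its strip up to time $t$ has area at
least $t/\pi$. Chebyshev's inequality gives the upper bound in (i), so that $\tau<\infty$. A
tie between two gates has probability zero, since one of the two translates is uniform given
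the other. A tie within one gate requires a vertical vector in $L$, which also has
probability zero. Absolute continuity follows from Siegel's formula and \eqref{eq:camp}.

For the lower bound in (i), choose $s_0>0$ with $s_0\sum_j(a_j+1)\le1/2$. For $t$ large the
box $[s_0/2,s_0]\times[-s_0/t,s_0/t]$ contains at most one primitive vector $v$ of $L$, so it
contains one with probability $6s_0^2/(\pi^2t)$. In that case $\det(v,\cdot)$ modulo $1$ is
constant on $\Lambda_j$, and its value is uniformly distributed. On the strip of $j$ up to
time $t$, $\det(v,\cdot)$ ranges over an interval of length at most $s_0(a_j+1)$. Hence
$\tau>t$ with conditional probability at least $1/2$.

(ii) Fix $L$ without horizontal or vertical vectors. On the product of copies of $\R^2/L$
indexed by the gates, consider the flow $z_j\mapsto z_j-(s,0)$, which preserves the uniform
probability. The sets $\{z_p=(0,\sigma_pw),\ |w|<1\}$ form a cross section. It is met by
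every orbit, since the flow on each factor is minimal. The flux through the section is
$a_c\,\nu_c(p,dw)$ times the uniform law of $(z_j)_{j\ne p}$, and \eqref{eq:exit} describes
the first return. The return map preserves the flux, and the integral of the return time is
$1$. It remains to average over $L$.

(iii) Let $p'\ne p$. By \eqref{eq:camp}, the density of an exit at $(p',w',s)$ is
$|\sigma_{p'}|$ times the probability that no strip contains a point before time $s$, when
$\Lambda_{p'}$ is replaced by $L+(s,\sigma_{p'}w')$. The mean number of such points is still
$s\,a_c$, by Siegel's formula for the gates $p,p'$ and by \eqref{eq:camp} for the others. So
the density is at least $|\sigma_{p'}|(1-s\,a_c)$.

Let now $p'=p$, and suppose that $(s,\sigma_p(w'-w))$ is a primitive vector of $L$, with
$|w'|<1$ and $0<s<1/a_c$. An earlier point of $\Lambda_p$ in the strip would form, with
$(0,\sigma_pw)$ and $(s,\sigma_pw')$, a triangle of area at most $s\,a_p/2<1/2$. The three
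points would then be collinear, contradicting primitivity. Given $L$, the other gates produce
an earlier point with probability at most $s\,a_c$. So the density is at least
$6\pi^{-2}|\sigma_p|(1-s\,a_c)$. In both cases, integration over $0<s<1/a_c$ gives (iii).

(iv) The two exits come from the same lattice point, unless $\tau>t$ or $L$ has a point in
the symmetric difference of the rectangles $(0,t]\times\sigma_p(-1-w,1-w)$ and
$(0,t]\times\sigma_p(-1-\hat w,1-\hat w)$. When they do, $w'-\hat w'$ equals $w-\hat w$ if
$p'=p$, and $0$ otherwise. \qed

\begin{definition}[Hopping process]\label{def:hop}
Let $c_0=0$, $t_0=0$, $p_0=\circ$, $b_{-1}=0$, and let $b_0$ be uniform in $(-1,1)$. Given
the past, draw an exit $(p',w',\tau)$ from $c_n$ according to
\eqref{eq:lat}-\eqref{eq:exit}, with $(p,w)=(p_n,b_{n-1})$. Let $c_{n+1}$ be the neighbour to
which $p'$ leads, and set
$$p_{n+1}=\overline{p'}\;,\qquad b_{n+1}=w'\;,\qquad t_{n+1}=t_n+\tau\;.$$
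\end{definition}
The states $\s_n:=(p_n,b_{n-1},b_n)$ form a Markov chain.

\section{Proof of Theorem \ref{thm:kin}}\label{sec:kin}

The proof has three steps. We first introduce exit events which are stable under small
displacements, and which carry almost all the mass of the limiting law (Lemma
\ref{lem:mass}). We then show that, around most obstacles, the rotation of Lemma
\ref{lem:twist} realizes these events with the right frequency (Lemma \ref{lem:path}).
Finally we show that each of them maps curves of orbit centers onto curves of the same kind,
so that the argument can be iterated (Lemma \ref{lem:step}).

We use the parameters
\begin{equation}\label{eq:par}
M:=\lceil\e^{-\gamma}\rceil\;,\qquad h:=M^{-3}\;,\qquad\eta:=M^{-14}\;,\qquad
\zeta:=1/\lceil\e^{-1/100}\rceil\;.
\end{equation}
A quantity is called {\it negligible} if it is bounded by $CM^C\e^\kappa$, with absolute
constants $C,\kappa>0$ independent of $\gamma$. Only finitely many such bounds occur. We fix
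$\gamma$ so small that all of them are below $M^{-100}$ for small $\e$.

A {\it cell} is an interval $(i\eta,(i+1)\eta)$, $i\in\Z$, contained in $(-1+\eta,1-\eta)$.
For a cell $I$, we obtain $I^-$ by removing a length $\eta^2$ at both ends.

\begin{definition}[Frozen data]\label{def:frozen}
A center $c$ is admissible if it has at most $M$ gates, and no other center is at a distance
in $[0,h]\cup[2-h,2+h]$ from it. Parametrize each neighbour of an admissible center by the
angles $(\delta_+,\delta_-)\in\T^2$ of its two gates, see \eqref{eq:delta}, and divide $\T^2$
into squares of side $\zeta$. We denote by $\tilde\sigma_j,\tilde\lambda_j$ the values of
$\sigma_j,\lambda_j$ obtained by moving $(\delta_+,\delta_-)$ to the center of its square,
and set $\tilde\sigma_\circ=\tilde\lambda_\circ=0$.
\end{definition}

This parametrization maps $\{0<r<2\}$ bijectively onto the band $0<\delta_+-\delta_-<1/2$, and
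\begin{equation}\label{eq:jac}
r\sqrt{4-r^2}=2\sin\left(2\pi(\delta_+-\delta_-)\right),\qquad
r\,dr\,d\vartheta=\mathrm{const}\cdot r\sqrt{4-r^2}\;d\delta_+d\delta_-\;.
\end{equation}
For $h\le r\le2-h$ the first quantity is at least $h$, which is much larger than $\zeta$. So
the whole square lies in the band, the differences $\tilde\sigma_j-\sigma_j$ and
$\tilde\lambda_j-\lambda_j$ are negligible, and for all gates
$$1/(2\pi)\le|\sigma_j|,|\tilde\sigma_j|\le M^3\;,\qquad|\lambda_j|,|\tilde\lambda_j|\le M^3\;.$$

\begin{definition}[Outcome]\label{def:out}
Let $c$ be admissible. An outcome is a triple $o=(p',I',t)$, where $p'$ is a gate of $c$,
$I'$ is a cell, and $t\in\eta\Z\cap(0,M^3]$. An exit $(p',w',\tau)$ has outcome $o$ if
$w'\in I'$ and $t-\eta<\tau\le t$. Set
$$R_j:=(0,t]\times\left[-|\tilde\sigma_j|-M^4\eta,\ |\tilde\sigma_j|+M^4\eta\right],\qquad
R':=(t-\eta,t]\times\tilde\sigma_{p'}(I')^-\;.$$
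A family $(\Lambda_j)$ of subsets of $\R^2$, indexed by the gates, belongs to $\mathcal E_o$
if $\Lambda_j\cap R_j=\emptyset$ for all $j\ne p'$, while $\Lambda_{p'}\cap R_{p'}$ is a
single point, which lies in $R'$.
\end{definition}

There are at most $2M^{32}$ outcomes, and the sets $\mathcal E_o$ are disjoint. Let $p$ be a
gate of $c$ or $p=\circ$, and let $\tilde w\in\zeta\Z\cap[-1,1]$. We write $\varpi(o)$ for
the probability that the family \eqref{eq:lat}, with $\sigma_pw$ replaced by
$\tilde\sigma_p\tilde w$, belongs to $\mathcal E_o$.

\begin{lemma}\label{lem:mass}
If $c$ is admissible and has a neighbour, then $\sum_o\varpi(o)\ge1-CM^{-3}$. If
$w-\tilde w$ is negligible, the exit with data $(p,w)$ has outcome $o$ with probability at
least $\varpi(o)$.
\end{lemma}

\pf The second claim holds because the margins $M^4\eta$ and $\eta^2$ absorb negligible
changes of the data. For the first, consider the exit defined with the frozen data. Its time
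exceeds $M^3$ with probability at most $\pi M^{-3}$. Otherwise one of the $\mathcal E_o$
occurs, except in the following cases, in which only times up to $M^3$ are considered.
\begin{itemize}
\item Some $\Lambda_j$ has a point in the two margins of width $M^4\eta$ along its strip. The
mean number of such points is at most $2M^8\eta$.
\item Some $\Lambda_j$ has a point in its strip whose ordinate is in none of the sets
$\tilde\sigma_jI^-$. The mean number is at most $6M^7\eta$.
\item Two different gates have points in their strips in the same time interval
$(t-\eta,t]$. One of the translates is uniform given $L$ and the other, so the mean number of
such pairs is at most $M^2(2M^3\eta)^2M^3/\eta=4M^{11}\eta$.
\item One gate has two such points. Then $L$ has a nonzero vector in
$[-\eta,\eta]\times[-2M^3,2M^3]$, which has probability at most $8M^3\eta$.
\end{itemize}
All these bounds are $O(M^{-3})$. \qed

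We turn to the rotation. Introduce the lattices of covolume one
$$L_\e(\alpha):=\left\{\left(\e k,\ \e^{-1}(k\alpha-m)\right):\ k,m\in\Z\right\},$$
and, for $p,\tilde w$ as above and every gate $j$ of $c$, the translates
\begin{equation}\label{eq:Leps}
\Lambda^\e_j(b):=L_\e(\alpha(b))+\left(0,\ \frac{\delta_p-\delta_j}\e+\tilde\sigma_p\tilde w
+(\tilde\lambda_p-\tilde\lambda_j)\,b\right).
\end{equation}

\begin{definition}[Pathologies]\label{def:path}
A center $c$ is regular if it is admissible and, for all $p$, $\tilde w$, all cells $I$ and
all outcomes $o$,
\begin{equation}\label{eq:reg}
Z:=\frac1\eta\left|\left\{b\in I:\ (\Lambda_j^\e(b))_j\in\mathcal E_o\right\}\right|\ \ge\
\varpi(o)-M^{-40}\;.
\end{equation}
Otherwise it is pathological.
\end{definition}

\begin{lemma}\label{lem:path}
The probability that some center $c$ with $|c|\le2M$ is pathological is at most $C_\rho/M$.
\end{lemma}

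The proof uses two facts. The first is the effective equidistribution of pieces of long
closed horocycles \cite{St1,St2}: for every interval $U\subset[0,1]$ and every smooth
function $F$ on the space of lattices of covolume one,
\begin{equation}\label{eq:horo}
\left|\int_UF(L_\e(\alpha))\,d\alpha-|U|\,E\,F(L)\right|\le C\e^{1/2}\,\|F\|_{C^4}\;,
\end{equation}
where the norm is the supremum of the derivatives of order at most four along the action of
$SL_2(\R)$. (Any positive power of $\e$ and any finite order would be enough.) The second
fact is elementary.

\begin{lemma}\label{lem:dec}
Let $g:[0,1]\times\T\to[0,1]$ be measurable, with
$\int_\T|g(\alpha,x+\alpha)-g(\alpha,x)|\,dx\le\theta$ for all $\alpha$. Then, for every
bounded $f$ on $\T$ and every $n\ge1$,
$$\int_0^1\left|\int_\T g(\alpha,x)f(x)\,dx-\int_\T g(\alpha,x)\,dx\int_\T f(x)\,dx\right|d\alpha
\le\left(n\theta+n^{-1/2}\right)\|f\|_\infty\;.$$
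\end{lemma}

\pf Replacing $f(x)$ by $f(x+i\alpha)$ changes $\int gf$ by at most $i\theta\|f\|_\infty$. We
may thus replace $f(x)$ by $n^{-1}\sum_{i=1}^nf(x+i\alpha)$, at the cost
$n\theta\|f\|_\infty$. For $(x,\alpha)$ uniform in $\T^2$, the points $x+i\alpha$ are uniform
and pairwise independent. So this average is within $n^{-1/2}\|f\|_\infty$ of $\int f$ in
$L^2(\T^2)$. \qed

\noindent{\em Proof of Lemma \ref{lem:path}.} We use the symmetry of the Palm measure
\begin{equation}\label{eq:palm}
\EE\sum_{c\in\omega}f(\omega,c)=\EE\sum_{c\in\omega}f(\omega-c,-c)\;,\qquad f\ge0\;.
\end{equation}
It shows that the mean number of pathological centers in the ball of radius $2M$ equals
$\EE[N;\ 0\mbox{ is pathological}]$, where $N$ is the number of all centers in the ball.
Since $N$ has Poisson tails, it suffices to prove that the origin is pathological with
probability at most $C_\rho M^{-3}$. The probability that it is not admissible satisfies this
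bound.

Condition on the number of neighbours of the origin and on their squares in Definition
\ref{def:frozen}, assuming that these are compatible with admissibility. The frozen data are
then fixed. The neighbours are independent, and by \eqref{eq:jac} the density of each of them
on its square is constant up to a factor $1+O(\zeta/h)$. Hence the conditional law of the
angles $(\delta_j)$ is at most twice the law under which they are independent and uniform in
intervals of length $\zeta$. We work with the latter law, and denote by
$\psi_j\le1/\zeta$ the density of $\delta_j$. Fix $p,\tilde w,I,o$, and condition also on
$\delta_p$.

\smallskip
\noindent{\bf (a) Concentration.} The indicator in \eqref{eq:reg} is a product over the gates
of indicators $g_j(\alpha,\delta_j)$, where $\alpha=\alpha(b)$ is used as a variable in place
of $b$. The factor $j=p$, if present, does not depend on the angles. We set $g_j=0$ for
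$\alpha\notin\alpha(I)$, and $\bar g_j(\alpha):=\int_\T g_j(\alpha,x)\,dx$.

Let $j\ne p$. The points of $\Lambda_j^\e$ lie on vertical columns at mutual distance $\e$.
Under a horizontal translation by at most $\e$, at most three columns cross the abscissas
$0$, $t-\eta$, $t$. A given column has a point at the height of $R_j$ for a set of
$\delta_j\in\T$ of measure at most $CM^3\e$. Therefore:
\begin{equation}\label{eq:shift}
\mbox{such a translation changes $g_j(\alpha,\cdot)$ on a set of measure at most }CM^3\e\;.
\end{equation}
As $(\e,\alpha/\e)\in L_\e(\alpha)$, adding $\alpha$ to $\delta_j$ amounts to a horizontal
translation by $\e$. So Lemma \ref{lem:dec} applies to $g_j$ with $\theta=CM^3\e$, and we
take $n=\lceil\e^{-2/3}\rceil$.

Let $\alpha_1,\alpha_2$ be the rotation numbers of two independent uniform points of $I$. By
\eqref{eq:dalpha} their density is at most $4/\eta$. Apply Lemma \ref{lem:dec} first in the
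variable $\alpha_1$ with $f=g_j(\alpha_2,\cdot)\psi_j$, and then in $\alpha_2$ with
$f=\psi_j$. We find that the two differences
$$\int_\T g_j(\alpha_2,\cdot)\,\psi_j-\bar g_j(\alpha_2)\;,\qquad
\int_\T g_j(\alpha_1,\cdot)\,g_j(\alpha_2,\cdot)\,\psi_j-\bar g_j(\alpha_1)\,\bar g_j(\alpha_2)$$
have mean absolute value at most $CM^C\e^{1/3}/\zeta$. By independence of the angles, the
first two moments of $Z$ are averages of products of these integrals. All factors lie in
$[0,1]$, so the errors add. With $\bar Z:=\eta^{-1}\int_I\prod_j\bar g_j(\alpha(b))\,db$, we
obtain
\begin{equation}\label{eq:cheb}
E\,(Z-\bar Z)^2\le CM^C\e^{1/3}\zeta^{-1}\;,\qquad
\Prob\left(|Z-\bar Z|>\zeta\right)\le CM^C\e^{1/3}\zeta^{-3}\;.
\end{equation}

\noindent{\bf (b) Value of $\bar Z$.} Let $F(L)$ be the conditional probability, given $L$,
of the event which defines $\varpi(o)$. The rectangle $[0,\e)\times[0,1/\e)$ is a fundamental
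domain for $L_\e(\alpha)$. A uniform translate of this lattice is therefore obtained from
$\Lambda_j^\e$ by taking $\delta_j$ uniform in $\T$ and adding a horizontal translation
smaller than $\e$. By \eqref{eq:shift}, the difference
$\prod_j\bar g_j(\alpha)-F(L_\e(\alpha))$ is negligible.

Let $V$ be the ball of radius $\e^{1/10}$ around the identity of $SL_2(\R)$. Replace
$(L,z_j)$ by $(AL,Az_j)$ with $A\in V$. The relevant points move by at most
$d:=CM^3\e^{1/10}$, and the entrance point $(0,\tilde\sigma_p\tilde w)$ does not move. Let
$F^-(L)$ be the conditional probability that the event occurs and that no point, except the
entrance point, is within distance $d$ of the boundaries of the rectangles attached to its
gate. Then
$$F^-(L)\le F(AL)\quad(A\in V)\;,\qquad E\,F^-(L)\ge\varpi(o)-CM^Cd\;,$$
the second inequality by Siegel's formula and \eqref{eq:camp}. Average $F^-(A^{-1}L)$ against
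a smooth probability density supported in $V$. This gives a function $\tilde F\le F$, with the
same mean as $F^-$ and with $\|\tilde F\|_{C^4}\le C\e^{-4/10}$. By \eqref{eq:dalpha}, the
density of $\alpha(b)$ has supremum and total variation at most $CM^C$. Using
\eqref{eq:horo} for $\tilde F$ and integrating by parts, we conclude that
$\bar Z\ge\varpi(o)$ up to a negligible error.

\smallskip
Thus \eqref{eq:reg} holds when $|Z-\bar Z|\le\zeta$. There are at most $CM^C/\zeta$ choices
of $p,\tilde w,I,o$. By \eqref{eq:cheb}, the probability that one of them fails is at most
$CM^C\e^{1/3}\zeta^{-4}$, which is negligible. \qed

From now on $\omega$ is fixed.

\begin{definition}[Standard curve]\label{def:curve}
A standard curve $\Gamma$ at $c$ consists of an entrance $p$ (a gate of $c$, or $\circ$), a
cell $I$, and a $C^1$ function $u:I\to(-1,1)$ with $|u'|\le\sqrt\e$. It represents the family
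of collisions with $c$ whose incoming orbit centers are
$$(x,b)=\left(\delta_p+\e\,G_p(u(b),b),\ b\right),\qquad b\in I\;.$$
A standard curve $\Gamma_1=(\overline{p'},I',u_1)$ is a child of $\Gamma$ if
$u_1(I')\subset I$ and there is $k\ge1$ such that, for every $w'\in I'$, the trajectory
issued from the point $b=u_1(w')$ of $\Gamma$ makes exactly $k$ collisions with $c$ and then
hops through $p'$ with impact parameter $w'$. The weight of the child is $\inf_{I'}|u_1'|$.
Its outcome is that of $(p',w',\e k)$.
\end{definition}

\begin{lemma}\label{lem:step}
Let $\Gamma=(p,I,u)$ be a standard curve at a regular center, and let
$\tilde w\in\zeta\Z\cap[-1,1]$ be within $\zeta$ of a value of $u$. There is a finite family
of children of $\Gamma$, with disjoint intervals $u_1(I')$, such that for every $o$ those
with outcome $o$ have total weight at least $\varpi(o)-2M^{-40}$.
\end{lemma}

\pf Note that $u(b)-\tilde w$ is negligible on $I$. By Lemmas \ref{lem:twist} and
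\ref{lem:gate}, after $k$ consecutive collisions with $c$ the orbit center is in the gate
$j$, with impact parameter $w'$ on the other obstacle, if and only if
$$H_{k,m,j}(b,w'):=\frac{\delta_p-\delta_j+k\alpha(b)-m}\e+G_p(u(b),b)-G_j(w',b)=0$$
for some $m\in\Z$. By admissibility, the obstacle $c$ overlaps no other one, and only the
annuli of its neighbours meet $\mathcal A_c$. Let $(\e k,Y_{k,m,j}(b))$ be the point of
\eqref{eq:Leps} with indices $k,m$. Uniformly in $k,m,b$ and $|w'|\le1$,
\begin{equation}\label{eq:HY}
H_{k,m,j}(b,w')-\left(Y_{k,m,j}(b)-\tilde\sigma_jw'\right)\quad\mbox{is negligible.}
\end{equation}

Let $o=(p',I',t)$. Take $b_*\in I$, at distance at least $\sqrt\e$ from the ends of $I$, such
that $(\Lambda^\e_j(b_*))_j\in\mathcal E_o$. Let $k,m$ be the indices of the point in $R'$,
and $H:=H_{k,m,p'}$. By \eqref{eq:HY} and the definition of $(I')^-$, the function
$H(b_*,\cdot)$ has a zero in $I'$. Moreover
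$$\partial_bH=\frac{k\alpha'(b)}\e+O(M^3)\;,\qquad
\partial_{w'}H+\sigma_{p'}\quad\mbox{is negligible.}$$
By \eqref{eq:dalpha}, $\alpha'(b)/\alpha'(b_*)-1$ is negligible for $|b-b_*|\le\sqrt\e$. The
implicit function theorem gives a solution $b=u_1(w')$ of $H=0$ through $b_*$, with
\begin{equation}\label{eq:slope}
u_1'=\frac{\e\,\sigma_{p'}}{k\,\alpha'(b_*)}\,(1+\mbox{negligible})\;.
\end{equation}
This slope is $O(M^3\e)$, much smaller than $\sqrt\e$. So the solution extends to the whole
of $I'$ and stays within $\sqrt\e$ of $b_*$.

We check that no other obstacle interferes. Let $b\in u_1(I')$ and $1\le l\le k$. By
\eqref{eq:slope}, each ordinate $Y_{l,m',j}$ changes by at most $2M^3\eta$ between $b_*$ and
$b$. Unless $(l,m',j)=(k,m,p')$, the definition of $\mathcal E_o$ then gives
$$|Y_{l,m',j}(b)|>|\tilde\sigma_j|+M^4\eta/2\;,$$
and by \eqref{eq:HY} the function $H_{l,m',j}(b,\cdot)$ has no zero in $[-1,1]$. So the first
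$k-1$ outgoing orbits meet only the obstacle $c$, and the $k$-th one meets exactly one other
obstacle, through $p'$. Thus $(\overline{p'},I',u_1)$ is a child with outcome $o$, and
$b_*\in u_1(I')$.

Since $H$ is strictly monotone in $b$, the child is determined by $(k,m,p',I')$. These data
can in turn be read from the trajectory of any $b\in u_1(I')$. Hence distinct children have
disjoint intervals, and there are finitely many. By \eqref{eq:reg}, the intervals of the
children with outcome $o$ have total length at least $\eta(\varpi(o)-M^{-40})-2\sqrt\e$. By
\eqref{eq:slope}, each weight equals $|u_1(I')|/\eta$ up to a negligible relative error. \qed

\noindent{\em End of the proof of Theorem \ref{thm:kin}.} By Lemma \ref{lem:path} we may
assume that all the centers with $|c|\le2M$ are regular. We may also assume that the origin
has a neighbour.

We define a Markov chain of standard curves $\Gamma_n=(p^\Gamma_n,I_n,u_n)$, $n\le M$, with
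killing. Start from $\Gamma_0=(\circ,I_0,0)$, each cell having probability $\eta/2$, and pass
to one of the children of Lemma \ref{lem:step} with probability equal to its weight. The
weights sum to at most one, since the intervals are disjoint. The mechanical trajectory
follows a given sequence $\Gamma_0,\dots,\Gamma_M$ when $b_0^\e$ belongs to
$u_1\circ\dots\circ u_M(I_M)$. These sets are disjoint, and
$$\mathbf P_\omega\left(b^\e_0\in u_1\circ\dots\circ u_M(I_M)\right)\ \ge\
\frac\eta2\prod_{n=1}^M\inf|u_n'|\;.$$
The right hand side is the probability of the sequence for the chain. So the two can be
realized together in such a way that the particle follows the chain whenever the chain
survives $M$ steps.

It remains to couple the chain with the hopping process. Let $I_0$ be the cell containing
$b_0$; there is none with probability $\eta$. Suppose that up to step $n<M$ the two have used
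the same gates, and that
\begin{equation}\label{eq:ind}
\sup_{b\in I_i}|b-b_i|\le(i+1)\,\eta\qquad(0\le i\le n)\;.
\end{equation}
Choose a value $\hat w$ of $u_n$. Then $|\hat w-b_{n-1}|\le n\eta$: indeed
$\hat w\in I_{n-1}$ if $n\ge1$, and $\hat w=b_{-1}=0$ if $n=0$. Compare the outcome of
$\Gamma_{n+1}$ with that of an exit with data $(p_n,\hat w)$. By Lemmas \ref{lem:mass} and
\ref{lem:step}, both take each value $o$ with probability at least $\varpi(o)-2M^{-40}$, and
these lower bounds sum to at least $1-CM^{-3}$. So the two outcomes can be made equal with
probability $1-CM^{-3}$. Next, couple the exits with data $(p_n,\hat w)$ and $(p_n,b_{n-1})$
by Proposition \ref{prop:exit}(iv) with $t=M^3$. This fails with probability at most
$\pi M^{-3}+2M^7\eta$.

If both couplings succeed, the gates at step $n+1$ agree, and $b_{n+1}$ is within $n\eta$ of
$I_{n+1}$, so that \eqref{eq:ind} holds for $i=n+1$. Moreover $t_{n+1}-t_n$ is within $\eta$
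of $\e k\le M^3$, hence within $2\eta$ of $t^\e_{n+1}-t^\e_n$ by \eqref{eq:time}. After $M$
steps the total probability of failure is at most $CM^{-2}$, and the errors in the times and
in the impact parameters are at most $2M\eta$. For small $\e$ both bounds are below
$\e^\gamma$. \qed

\section{Proof of Theorem \ref{thm:diff}}\label{sec:diff}

Fix $\rho>\rho_c$. We first show that the hopping process, seen from the particle, satisfies
a sector condition (Lemma \ref{lem:sector}). From this we obtain the invariance principle and
the bounds \eqref{eq:comp} (Proposition \ref{prop:clt}). We then check that $D_*>0$ (Lemma
\ref{lem:pos}).

A state $\s=(p,w,b)$ consists of a gate $p$ of some center $c$ and of two impact parameters.
We identify pairs $(\omega,\s)$ which differ by a translation, so that we may take $c=0$, and
we introduce the probability measure
$$Q:=\frac{a_0}{\bar a}\,\PP^\infty(d\omega)\,\nu_0(p,dw)\,\frac{db}2\;,\qquad
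\bar a:=\EE^\infty a_0\;.$$
Here $\bar a<\infty$, because $\EE\,a_0=\rho\int_0^22a(r)\,2\pi r\,dr=4\pi\rho$. Consider the
operators
$$Kf(p,w,b)=\int f(p',w',b)\,K_c(p,w;p',dw')\;,\qquad
\Pi f(p,w,b)=\int f(p',w',b)\,\nu_c(p',dw')\;,$$
$$Jf(p,w,b)=f(\bar p,b,w)\;,$$
where the integrals include the sum over $p'$. The transition operator of $(\s_n)$ is $P=KJ$.
The measure $Q$ is invariant for $K$ by Proposition \ref{prop:exit}(ii), and for $J$ by
\eqref{eq:palm} and $a_p=a_{\bar p}$. On $L^2(Q)$, $J$ is a unitary involution, $\Pi$ is an
orthogonal projection, and $K$ is a contraction with $K\Pi=\Pi K=\Pi$. Until the end of
Proposition \ref{prop:clt} the chain is started from $Q$.

Let $\mathcal F$ be the space of functions $F=\beta\,c^{(1)}+f$, with $\beta\in\R$ and
$f\in L^2(Q)$. The operators above act on $\mathcal F$ without changing $\beta$, so that
differences such as $F-JF$ belong to $L^2(Q)$. We write $\|\cdot\|$ for $L^2$ norms, and
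$$\nabla F:=F(\s_1)-F(\s_0)\;,\qquad
N(F)^2:=\|F-\Pi F\|^2+\|JF-\Pi JF\|^2+\|\Pi F-\Pi JF\|^2\;.$$

\begin{lemma}\label{lem:sector}
For $F\in\mathcal F$ and $f\in L^2(Q)$,
\begin{equation}\label{eq:N}
\kappa_0N(F)^2\le\|\nabla F\|^2\le3N(F)^2\;,\qquad\|F-JF\|^2\le2N(F)^2\;,
\end{equation}
and the form $\mathcal B(f,F):=\langle f,(1-P)F\rangle$ satisfies
\begin{equation}\label{eq:sector}
\mathcal B(f,f)=\tfrac12\|\nabla f\|^2\;,\qquad
|\mathcal B(f,F)|\le C\,\|\nabla f\|\,\|\nabla F\|\;.
\end{equation}
The stationary chain is ergodic.
\end{lemma}

\pf If $\s'$ is drawn from $K(\s_0,\cdot)$, then $\s'$ has law $Q$, and it has the same
$(c,b)$ as $\s_0$. Hence
$$\nabla F=(JF-\Pi JF)(\s')+(\Pi JF-\Pi F)(\s_0)-(F-\Pi F)(\s_0)\;,$$
which gives the upper bound on $\|\nabla F\|$. If $\s'$ is drawn from $\Pi(\s_0,\cdot)$
instead, the three terms are orthogonal. Since $K\ge\kappa_0\Pi$ as kernels by Proposition
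\ref{prop:exit}(iii), the lower bound follows. The last inequality in \eqref{eq:N} is
obtained by splitting $F-JF$ along $\Pi$ and $1-\Pi$.

The identity in \eqref{eq:sector} follows from stationarity. From $1-P=(1-J)+(1-K)J$ we get
$$\mathcal B(f,F)=\tfrac12\langle f-Jf,\,F-JF\rangle+\langle f-\Pi f,\,(1-K)(JF-\Pi JF)\rangle\;,$$
so that $|\mathcal B(f,F)|\le3N(f)N(F)$.

Finally, if $Pf=f$ then $N(f)=0$, hence $f=\Pi f=Jf$. Thus $f$ depends only on $(c,b)$, and
$f(c,b)=f(c',w)$ for neighbours $c,c'$ and almost all $b,w$. So $f$ is constant on the
infinite cluster. This cluster being unique, the constant is a translation invariant function
of the Poisson process, hence deterministic. \qed

\begin{proposition}\label{prop:clt}
There is $D$ satisfying \eqref{eq:comp} such that the conditional law of
$n^{-1/2}(c_{[nt]}-c_0)$, $t\ge0$, given $(\omega,\s_0)$, converges in $Q$-probability to the
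law of $\sqrt{2D/\bar a}\,W$.
\end{proposition}

\pf We follow the scheme of \cite{KV,Va,KLO}.

\smallskip
\noindent{\bf (a) A maximal inequality.} We claim that, for $f\in L^2(Q)$,
\begin{equation}\label{eq:max}
E\max_{k\le n}|f(\s_k)-f(\s_0)|^2\le Cn\,\|\nabla f\|^2\;.
\end{equation}
For $v\in L^2(Q)$, both $(1-P)v$ and $(1-P^*)v$ have norm at most $\|\nabla v\|$, and
$$(1-P)v(\s_i)+(1-P^*)v(\s_{i+1})=\left[v(\s_{i+1})-Pv(\s_i)\right]+\left[v(\s_i)-P^*v(\s_{i+1})\right].$$
The brackets are the increments of a forward and of a backward martingale, with variance at
most $\|\nabla v\|^2$. By Doob's inequality,
\begin{equation}\label{eq:fb}
E\max_{k\le n}\Big|\sum_{i<k}(2-P-P^*)v(\s_i)\Big|^2\le Cn\,\|\nabla v\|^2\;.
\end{equation}
Let $\mathcal H$ be the $L^2$ closure of $\{\nabla v:\ v\in L^2(Q)\}$. By \eqref{eq:sector}
and the Riesz theorem, there are $v_l\in L^2(Q)$ such that $\nabla v_l$ converges in
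$\mathcal H$ to a limit of norm at most $C\|\nabla f\|$, and
$$\mathcal B(\phi,f)=\lim_lE[\nabla\phi\,\nabla v_l]=\lim_l\langle\phi,(2-P-P^*)v_l\rangle
\qquad\mbox{for all }\phi\in L^2(Q)\;.$$
The sequence $(2-P-P^*)v_l$ is Cauchy in $L^2(Q)$, so its limit is $(1-P)f$. Thus the partial
sums of $(1-P)f$ satisfy \eqref{eq:fb} with $\nabla f$ on the right. Since
$f(\s_k)-f(\s_0)+\sum_{i<k}(1-P)f(\s_i)$ is a martingale whose increments have variance at
most $\|\nabla f\|^2$, \eqref{eq:max} follows.

\smallskip
\noindent{\bf (b) Martingale approximation.} By \eqref{eq:sector}, $\mathcal B$ extends to a
bounded coercive form on $\mathcal H$, and $\mathcal B(\cdot,c^{(1)})$ to a bounded
functional. The Lax-Milgram theorem gives $f_l\in L^2(Q)$ such that, with $F_l:=c^{(1)}+f_l$,
$$\nabla f_l\to\Xi\quad\mbox{in }\mathcal H\;,\qquad
\mathcal B(\cdot,F_l)\to0\quad\mbox{in the dual norm.}$$
Set $\Delta:=\lim\nabla F_l=c_1^{(1)}-c_0^{(1)}+\Xi$. Since $(P-1)F_l$ is the conditional
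mean of $\nabla F_l$ given $(\omega,\s_0)$, the conditional mean of $\Delta$ is zero.
Therefore
$$c_k^{(1)}-c_0^{(1)}=\sum_{i<k}\Delta(\s_i,\s_{i+1})-\sum_{i<k}\Xi(\s_i,\s_{i+1})\;,$$
where the first sum is a martingale with stationary ergodic increments. In the second sum
write $\Xi=\nabla f_l+(\Xi-\nabla f_l)$. By stationarity
$E\max_{k\le n}f_l(\s_k)^2=o(n)$, and \eqref{eq:max} extends to $\mathcal H$ by continuity.
Letting $n\to\infty$ and then $l\to\infty$, we find that the maximum over $k\le n$ of the
second sum is $o(\sqrt n)$ in $L^2$.

The second coordinate is treated in the same way. By the ergodic theorem, the conditional
covariances and the Lindeberg sums of the martingale converge almost surely. So the
martingale invariance principle holds conditionally on $Q$-almost every initial point. By
rotation invariance, the limiting covariance is $\|\Delta\|^2$ times the identity. This
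proves the convergence, with $D:=\bar a\,\|\Delta\|^2/2$.

\smallskip
\noindent{\bf (c) Comparison with the network.} Let $\mathcal F_0$ be the set of
$G=c^{(1)}+\varphi\in\mathcal F$ which depend only on $\omega$ and on the center $c$. Each
neighbour has two gates, and the bounded $\varphi$ are dense. Hence, by \eqref{eq:Dstar},
\begin{equation}\label{eq:inf}
\|\nabla G\|=\|G-JG\|\quad(G\in\mathcal F_0)\;,\qquad
\inf_{G\in\mathcal F_0}\|G-JG\|^2=2D_*/\bar a\;.
\end{equation}
For $G\in\mathcal F_0$ we have $F_l-G\in L^2(Q)$, and
$$\tfrac12\|\nabla(F_l-G)\|^2=\mathcal B(F_l-G,F_l)-\mathcal B(F_l-G,G)\;.$$
The first term on the right tends to zero. By \eqref{eq:sector} we get
$\|\Delta-\nabla G\|\le C\|\nabla G\|$, and \eqref{eq:inf} gives $D\le CD_*$.

Conversely, let $G_l\in\mathcal F_0$ be the average of $\Pi F_l$ over $b$. By Jensen's
inequality and \eqref{eq:N},
$$\|G_l-JG_l\|\le\|\Pi F_l-J\Pi F_l\|\le\|F_l-JF_l\|+2\|F_l-\Pi F_l\|
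\le4\kappa_0^{-1/2}\|\nabla F_l\|\;.$$
Letting $l\to\infty$ and using \eqref{eq:inf}, we obtain $D\ge\kappa_0D_*/16$. \qed

\begin{lemma}\label{lem:pos}
For every $\rho>\rho_c$ we have $0<D_*(\rho)<\infty$.
\end{lemma}

\pf The choice $\varphi=0$ gives $D_*\le2\bar a$. The lower bound is a classical consequence
of the following theorem \cite{Ta,FM} on the stationary Poisson process: if $\rho>\rho_c$,
there is $\kappa>0$ such that, with probability tending to one as $\ell\to\infty$, the square
$[0,\ell]^2$ is crossed from left to right by at least $\kappa\ell$ vertex-disjoint paths of
neighbours.

Let $B=[-2,\ell+2]^2$. The mean number of points of $B$ in finite clusters of diameter at
least $\ell/2$ is $o(\ell^2)$, while a crossing has at least $\ell/3$ vertices. So for large
$\ell$, with probability at least $1/2$, there are $\kappa\ell/2$ disjoint crossings in the
infinite cluster and at most $2\rho\ell^2$ points in $B$. Let $\varphi$ be bounded and
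$G(c)=c^{(1)}+\varphi(\omega-c)$. For large $\ell$, the squared increments of $G$ along a
crossing with $n$ vertices sum to at least $(\ell/2)^2/n$. By the Cauchy-Schwarz inequality,
their sum over all the crossings is at least
$$\frac{(\ell/2)^2(\kappa\ell/2)^2}{2\rho\ell^2}=\frac{\kappa^2\ell^2}{32\rho}\;.$$
Since $a\ge1/\pi$, the expectation of this sum is at most $\pi\rho|B|$ times the expectation
in \eqref{eq:Dstar}. Letting $\ell\to\infty$ gives $D_*\ge\kappa^2/(64\pi\rho^2)$. \qed

\noindent{\em End of the proof of Theorem \ref{thm:diff}.} By Proposition
\ref{prop:exit}(ii), the mean waiting time under $Q$ is $1/\bar a$. By ergodicity,
$t_n/n\to1/\bar a$ almost surely.

Now start the hopping process as in Definition \ref{def:hop}, with $\omega$ distributed
according to $\PP^\infty$. The first exit has a law absolutely continuous with respect to
$\nu_0$, and $b_0$ is uniform and independent of it. As $J$ preserves $Q$, the law of
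$(\omega,\s_1)$ is absolutely continuous with respect to $Q$. So the law of large numbers and
Proposition \ref{prop:clt} remain valid. Averaging over $\s_1$, we see that the conditional
law of $T_\e^{-1/2}c_{[\bar aT_\e t]}$ given $\omega$ converges, in $\PP^\infty$-probability,
to that of $\sqrt{2D}\,W$.

For small $\e$ we have $2\bar aT_\e\le\e^{-\gamma}$, and the coupling of Theorem
\ref{thm:kin} succeeds with probability tending to one. By \eqref{eq:kin} and the law of
large numbers, the number of hops of the particle before the time $2\pi\e^{-1}T_\e t$ is
$\bar aT_\e t+o(T_\e)$ in probability, uniformly in $t\in[0,1]$. Between two hops the
particle stays within distance $3$ of the center of the last obstacle. Since the limiting
paths are continuous, it follows that
$$\sup_{t\in[0,1]}\left|W^\e(t)-T_\e^{-1/2}c_{[\bar aT_\e t]}\right|\longrightarrow0$$
in probability. This proves the convergence of \eqref{eq:W}. The bounds \eqref{eq:comp} and
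$0<D<\infty$ follow from Proposition \ref{prop:clt} and Lemma \ref{lem:pos}. \qed

\end{document}
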